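\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\sk}{\mathsf k}
\newcommand{\sV}{\mathsf V}
\newcommand{\bO}{\mathbf O}
\newcommand{\bF}{\mathbf F}
\newcommand{\dU}{\dot{\mathbf U}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathbb O}
\newcommand{\TT}{\mathbb T}
\newcommand{\BA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fL}{\mathfrak L}
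\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Gra}{\on{Gra}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\pH}{{}^p\!H^0}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\iso}{\;\widetilde\to\;}

\begin{document}

\title[Twisted Satake equivalence over arbitrary rings]{Twisted geometric Satake equivalence over arbitrary coefficient rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group and $\Lambda$ a commutative noetherian ring. We consider the spherical perverse $\Lambda$-sheaves on determinant line bundles over the affine Grassmannian of $G$, with prescribed monodromy in $\Lambda^*$. We prove that, as a symmetric monoidal category, they form the M\"uger center of the category of modules over Lusztig's quantum group of $\check G$ over $\Lambda$. For a domain $\Lambda$ we determine exactly when this is the category of representations of the metaplectic dual group.
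\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $\sk$, and put $\bO=\sk[[t]]$, $\bF=\sk((t))$. For almost simple $G$, Finkelberg and Lysenko \cite{FL} studied the spherical perverse $\Qlb$-sheaves on a central extension of $G(\bF)$ whose central monodromy is a root of unity. They identified these with the representations of a reductive group, now called the metaplectic dual group. We replace $\Qlb$ by a commutative noetherian ring $\Lambda$. For $\sk=\CC$ every such ring and every monodromy in $\Lambda^*$ are allowed. For general $\sk$ we allow the usual $\ell$-adic and torsion rings, and $\ell$ may divide the order of the monodromy. Theorem~\ref{thm_main} identifies the resulting symmetric monoidal category with the M\"uger center of the category of modules over Lusztig's quantum group.

In this generality a reductive group cannot give the answer. If the monodromy has order $\ell$ and $\Lambda=\ZZ_\ell[\mu_\ell]$, the generic fibre is governed by the metaplectic dual group and the special fibre by the Langlands dual group. The quantum group joins the two, and reduction modulo $\ell$ is a Frobenius twist. Theorem~\ref{thm_domain} says for which domains $\Lambda$ the metaplectic dual group suffices. It does so over all fields, including those of characteristic $2$.

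The untwisted equivalence with ring coefficients is due to Mirkovi\'c and Vilonen \cite{MV}. With coefficients in a field of characteristic zero, the theorem of \cite{FL} was extended to reductive groups and general twistings by Reich \cite{Re}, Lysenko \cite{Ly}, Gaitsgory--Lysenko \cite{GL} and Zhao \cite{Zh}. The last paper also completes several points in the earlier proofs. We use this result as an input.

The closest work with other coefficients is by Dhillon, Li, Yun and Zhu \cite{DLYZ}; see also Sandvik \cite{Sa}. In \cite{DLYZ} the derived twisted spherical category is shown to be monoidally and $t$-exactly equivalent to the untwisted one of another group, in a framework that allows modular and integral $\ell$-adic coefficients. Combined with \cite{MV}, this gives the monoidal equivalence of Theorem~\ref{thm_domain} in the cases treated there. What we add is the commutativity constraint, arbitrary rings, and the whole range in which no comparison with an untwisted category is possible (Remark~\ref{rem_no_group}). Our results concern abelian categories only.

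A link with the quantum Frobenius was anticipated in the introduction of \cite{FL}, on the basis of the Gaitsgory--Lurie conjecture \cite{Ga}. Over a field of characteristic zero, the center of the quantum category is described by the quantum Frobenius of Lusztig \cite{Lu}; see Negron \cite{Ne} for roots of unity of arbitrary order.

The proof works over the group ring of the monodromy. There the endomorphism algebra of the fibre functor is not flat, but it embeds in the product of its characteristic zero fibres. So relations can be checked in these fibres, and the problem is to show that the quantum divided powers are integral. We do this by a fusion computation in rank one, followed by a simultaneous choice of pinnings in all the fibres.

\section{Main result}

\subsection{Notations}\label{sect_notations}
Fix a maximal torus and a Borel subgroup $T\subset B\subset G$. Let $U$ and $U^-$ be the unipotent radicals of $B$ and of its opposite. Write $X=X_*(T)$, let $X^+$ be the set of dominant coweights, and let $w_0\in W$ be the longest element of the Weyl group. As in \cite{FL}, the $\alpha_i$ are the simple coroots and the $\check\alpha_i$ are the simple roots. Put $d_\nu=\langle\nu,2\check\rho\rangle$ for $\nu\in X$. We write $\Gr^\lambda$, $S_\nu$ and $S^-_\nu$ for the orbits of $G(\bO)$, $U(\bF)$ and $U^-(\bF)$ through $t^\lambda$ or $t^\nu$ in $\Gr_G=G(\bF)/G(\bO)$.

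Fix representations $\sV_1,\dots,\sV_r$ of $G$ whose multisets of weights are stable under $-1$. Put $\kappa_j=\frac12\sum\check\nu\otimes\check\nu$, where $\check\nu$ runs over the weights of $\sV_j$. This is a $W$-invariant integral symmetric form on $X$. We assume that $\kappa_j(\alpha,\alpha)$ is even for every coroot $\alpha$. These conditions hold for $\fg$, for the Lie algebra of a simple factor of $G_{ad}$, and for any $\sV\oplus\sV^*$. They are inherited by Levi subgroups. Every $W$-invariant integral symmetric form has a positive multiple that is an integral combination of such $\kappa_j$. Thus, as in \cite{FL,Ly}, an arbitrary form is reached after extracting a root of the monodromy.

Let $\fL_j$ be the even line bundle on $\Gr_G$ with fibre $\det(\sV_j(\bO):g\sV_j(\bO))$ at $gG(\bO)$. These bundles define a torsor $\Gra_G\to\Gr_G$ under $\TT=\Gm^r$. We work in either of two settings.
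\begin{itemize}
\item[(B)] $\sk=\CC$ with the classical topology, $\Gamma=\pi_1(\TT)$, $\OO=\ZZ$, $\KK=\CC$, and $\Lambda$ is any commutative noetherian ring.
\item[(E)] $\sk$ is arbitrary, with the \'etale topology. A prime $\ell$ and an integer $N_0$ are invertible in $\sk$, and $\Gamma=\mu_{N_0}(\sk)^r$, $\OO=\ZZ_\ell$, $\KK=\Qlb$. The ring $\Lambda$ is a finite commutative algebra over $\ZZ_\ell$, $\QQ_\ell$ or $\Qlb$.
\end{itemize}
In both cases $\TT$ carries a natural $\Gamma$-torsor. Fix any homomorphism $\zeta:\Gamma\to\Lambda^*$ and let $\cL^\zeta$ be the associated local system on $\TT$. Let $g_j$ be a generator of the $j$-th factor of $\Gamma$, the same for each factor. Define elements of $\Gamma$ by
$$
\beta(\nu,\mu)=\prod_j g_j^{\kappa_j(\nu,\mu)},\qquad v_i=\prod_j g_j^{\kappa_j(\alpha_i,\alpha_i)/2},\qquad q_i=v_i^2 .
$$
By $W$-invariance, $\beta(\alpha_i,\nu)=v_i^{\langle\nu,\check\alpha_i\rangle}$. Elements of $\Gamma$ act on $\Lambda$-modules through $\zeta$. Let $\Gamma_\nu=\{\beta(\nu,\mu)^2\mid\mu\in X\}$, and let $I_\nu\subset\Lambda$ be the ideal generated by the $\zeta(g)-1$ with $g\in\Gamma_\nu$.

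Let $\cP_{G,\Lambda}$ be the category of $G(\bO)$-equivariant and $(\TT,\cL^\zeta)$-equivariant perverse $\Lambda$-sheaves on $\Gra_G$, with finitely generated stalks and finite-dimensional support. We shift them by $[-r]$, so that their pull-backs along local sections are perverse, and regard them as twisted sheaves on $\Gr_G$.

The stabilizer of $t^\lambda$ in $G(\bO)$ is connected. It acts on the fibre of $\fL_j$ by a character whose restriction to $T$ is $\pm2\kappa_j(\lambda,\cdot)$. So the preimage of $\Gr^\lambda$ in $\Gra_G$ carries an equivariant $\Gamma/\Gamma_\lambda$-torsor $\cT_\lambda$. The equivariant twisted local systems on $\Gr^\lambda$ are the sheaves $\cL_\lambda(Q)$ associated with $\cT_\lambda$ and a finitely generated $\Lambda/I_\lambda$-module $Q$. Let $j$ be the inclusion of $\Gr^\lambda$ and put
$$
\Delta_\lambda=\pH\bigl(j_!\cL_\lambda(\Lambda/I_\lambda)[d_\lambda]\bigr),\qquad \nabla_\lambda(Q)=\pH\bigl(j_*\cL_\lambda(Q)[d_\lambda]\bigr).
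$$

\subsection{Convolution and fusion}\label{sect_fusion}
We use the diagrams of \cite[2.2, 2.3]{FL}, with the truncation of \cite[\S4]{MV}. For $K_1,K_2\in\cP_{G,\Lambda}$, the sheaf $\pH(K_1\boxtimes^LK_2)$ descends to a twisted perverse sheaf on $\Gr_G\tilde\times\Gr_G$. Its direct image under the multiplication map $m$ is $K_1*K_2$. This is perverse because $m$ is stratified semismall \cite[Lemma 4.4]{MV}. The derived tensor products are bounded above, which is all that the definition requires.

Take the curve $\BA^1$ with coordinate $z$, and identify the Grassmannians at its points by translation. The same construction gives a complex $K_1*_{\BA^2}K_2$ on the Beilinson--Drinfeld Grassmannian over $\BA^2=\{(x,y)\}$. It is the proper direct image of a sheaf which is constant along $\BA^2$, locally in the smooth topology. Hence its $*$- and $!$-restrictions to the diagonal are the constant family $K_1*K_2$, the second one shifted by $[-2]$. Up to shift, $K_1*_{\BA^2}K_2$ is therefore the intermediate extension from the locus $x\ne y$. This gives a commutativity constraint, as in \cite[2.3]{FL}. We multiply it by the usual sign $(-1)^{d_\lambda d_\mu}$ on the components containing $t^\lambda$ and $t^\mu$. From now on $\cP_{G,\Lambda}$ denotes the resulting symmetric monoidal category.

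\subsection{The quantum group}
Let $\dU_\Lambda$ be Lusztig's modified quantum group with divided powers over $\Lambda$ \cite[Ch.~23, 31]{Lu}, with weight lattice $X$, simple roots $\alpha_i$ and parameters $\zeta(v_i)$. On each component of the Dynkin diagram the $v_i$ are the usual powers of one parameter. Generators from different components commute, and we apply the results of \cite{Lu} one component at a time.

Let $\Rep(\dU_\Lambda)$ be the category of modules $V=\bigoplus_{\nu\in X}V_\nu$ that are finitely generated over $\Lambda$. If $\tilde K_i$ acts on $V_\nu$ by $\beta(\alpha_i,\nu)$, the tensor product is given by
\begin{equation}\label{eq_coproduct}
\begin{aligned}
E_i^{(n)}&\mapsto\sum_{a+b=n}v_i^{ab}E_i^{(a)}\tilde K_i^{b}\otimes E_i^{(b)},\\
F_i^{(n)}&\mapsto\sum_{a+b=n}v_i^{ab}F_i^{(a)}\otimes\tilde K_i^{-a}F_i^{(b)} .
\end{aligned}
\end{equation}
The braiding sends $x\otimes y\in V_\nu\otimes V'_\mu$ to $\beta(\nu,\mu)^{-1}\Theta(y\otimes x)$ \cite[Ch.~32]{Lu}. By \cite[8.30]{Ja},
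\begin{equation}\label{eq_theta}
\Theta=\prod_{\gamma>0}\sum_{n\ge0}(-1)^nv_\gamma^{-n(n-1)/2}(v_\gamma-v_\gamma^{-1})^n[n]_\gamma!\,F_\gamma^{(n)}\otimes E_\gamma^{(n)},
\end{equation}
where the product is over the positive coroots in a suitable order.

The \emph{M\"uger center} $\cZ_{G,\Lambda}\subset\Rep(\dU_\Lambda)$ consists of the modules whose double braiding with every module is the identity. It is a symmetric monoidal category. By Lemma~\ref{lem_center} below, $V$ belongs to it if and only if
\begin{equation}\label{eq_center}
I_\nu V_\nu=0\ \text{ for all }\nu,\qquad (q_i-1)E_iV=(q_i-1)F_iV=0\ \text{ for all }i .
\end{equation}

\subsection{Main result}

\begin{thm}\label{thm_main}
There is an equivalence of symmetric monoidal categories
$$
\cP_{G,\Lambda}\iso\cZ_{G,\Lambda}
$$
which commutes with extension of scalars. It takes the cohomology with compact supports along $S_\nu$ to the $\nu$-weight space. It takes $\Delta_\lambda$ to the largest quotient of the Weyl module of highest weight $\lambda$ that satisfies \eqref{eq_center}.
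\end{thm}

Suppose now that $\Lambda$ is a domain. Put $X^\sharp=\{\nu\mid I_\nu=0\}$ and let $\delta_i$ be the order of $\zeta(q_i)$. Let $\check G_\zeta$ be the split reductive group over $\Lambda$ with weight lattice $X^\sharp$, simple roots $\delta_i\alpha_i$ and simple coroots $\check\alpha_i/\delta_i$. The indices with $\delta_i=\infty$ are omitted. The map $\nu\mapsto\zeta(\beta(\nu,\nu))=\pm1$ is a character of $X^\sharp$ which is trivial on the roots, so it is a central element $\epsilon\in\check G_\zeta$. Write $\Rep(\check G_\zeta)^\epsilon$ for the category of representations on finitely generated $\Lambda$-modules, with the sign rule for the parity defined by $\epsilon$.

\begin{thm}\label{thm_domain}
Let $\Lambda$ be a domain. There is a fully faithful exact symmetric monoidal functor $\Rep(\check G_\zeta)^\epsilon\to\cP_{G,\Lambda}$. Its image is closed under subquotients and contains every torsion-free object. It is an equivalence if and only if each of the ideals $I_\nu$ and $(\zeta(q_i)^n-1)$, $n\geq 1$, is zero or $\Lambda$. In particular, it is an equivalence over every field.
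\end{thm}

Under this functor the divided powers $e_i^{(n)},f_i^{(n)}$ of $\check G_\zeta$ act on each weight space as $\pm E_i^{(n\delta_i)},\pm F_i^{(n\delta_i)}$, and the other quantum divided powers act by zero. So extension of scalars to a residue field, where the $\delta_i$ may drop, is a Frobenius twist.

\medskip\noindent{\bf Examples.}
\begin{itemize}
\item Let $G$ be almost simple, $r=1$, $\sV_1=\fg$, $\Lambda=\Qlb$, and let $\zeta$ be the character $\zeta_a$ of \cite{FL}. Then $\check G_\zeta$ is the group $\check G_N$ of \cite[Theorem 1]{FL}. The sign $\epsilon$ is not displayed there; it appears in \cite{GL,Zh}. Theorem~\ref{thm_domain} gives the same equivalence over $\ZZ[\zeta_a,1/N]$ in setting (B).
\item Let $G=\on{PGL}_2$, $\sV_1=\fg$, $X=\ZZ$, and view $\zeta$ as a unit of $\Lambda$. The weight spaces of $\Delta_n$ are $\Lambda/(\zeta^{2n}-1,\zeta^{4k}-1)$ for $0\le k\le n$. If $\zeta$ has odd prime order $\ell$ and $\Lambda=\ZZ_\ell[\zeta]$, those of $\Delta_\ell$ are $\Lambda,\mathbb F_\ell,\dots,\mathbb F_\ell,\Lambda$. Its torsion-free quotient reduces to the Frobenius twist of the standard representation of $\on{SL}_2$.
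\item Let $G=\on{Sp}_{2n}$ with the double cover of \cite{FL}, so that $\check G_\zeta=\on{Sp}_{2n}$ in characteristic zero. Reduction modulo a prime over $2$ is the pull-back along the special isogeny $\on{SO}_{2n+1}\to\on{Sp}_{2n}$.
\end{itemize}

\begin{rem}\label{rem_no_group}
Let $\Lambda$ be a Dedekind domain for which the condition of Theorem~\ref{thm_domain} fails. Then some object of $\cP_{G,\Lambda}$ is not a quotient of a torsion-free one. By \cite{Se}, $\cP_{G,\Lambda}$ is not the category of representations of any flat affine group scheme over $\Lambda$. In particular, it is not an untwisted Satake category.
\end{rem}

\section{The M\"uger center}

\subsection{Equations}

\begin{lem}\label{lem_center}
A module $V$ lies in $\cZ_{G,\Lambda}$ if and only if it satisfies \eqref{eq_center}. In that case $\Theta=1$ on $V\otimes V'$ and on $V'\otimes V$ for all $V'$, and
\begin{equation}\label{eq_divided}
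(q_i^n-1)E_i^{(n)}V=(q_i^n-1)F_i^{(n)}V=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $w$ be a highest weight vector of weight $\mu$ in some module, and let $x\in V_\nu$. The double braiding sends $w\otimes x$ to
\begin{equation}\label{eq_double}
\beta(\nu,\mu)^{-2}\Bigl(w\otimes x-\sum_i(v_i-v_i^{-1})F_iw\otimes E_ix+\cdots\Bigr),
\end{equation}
where the first factors of the omitted terms have weights of depth at least two below $\mu$. In a Weyl module with regular $\mu$, the vectors $w$ and $F_iw$ are part of a basis. Such $\mu$ generate $X$. So if $V$ is central, then $I_\nu x=0$ and $(q_i-1)E_ix=0$. Using the lowest weight vector gives $(q_i-1)F_ix=0$.

Conversely, assume \eqref{eq_center}. The operators $E_\gamma,F_\gamma$ are conjugate to the simple ones under the braid group action on $V$ \cite[Ch.~41]{Lu}. So $v_\gamma-v_\gamma^{-1}$ annihilates them. By \eqref{eq_theta} we get $\Theta=1$, and $V$ is central. Finally, $(v_i^n-v_i^{-n})E_i^{(n)}=(v_i-v_i^{-1})E_iE_i^{(n-1)}$, and likewise for $F_i$.
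\end{proof}

Thus $\cZ_{T,\Lambda}$ is the category of graded modules with $I_\nu V_\nu=0$, with commutativity constraint $x\otimes y\mapsto\beta(\nu,\mu)\,y\otimes x$. The forgetful functor $\cZ_{G,\Lambda}\to\cZ_{T,\Lambda}$ is symmetric monoidal.

\subsection{Characteristic zero}
The next lemma is a form of the quantum Frobenius; compare \cite[Ch.~35]{Lu} and \cite{Ne}. We give a proof because we need all orders of the parameters and the precise tensor structure.

Let $\Lambda$ be a field of characteristic zero. On $X^\sharp$ the form $\beta$ takes values $\pm1$. It is the product of the sign rule for $\epsilon$ and an alternating form. Write the latter as $s(\nu,\mu)s(\mu,\nu)$, with $s:X^\sharp\times X^\sharp\to\{\pm1\}$ bilinear.

\begin{lem}\label{lem_char0}
There is a symmetric monoidal equivalence $\cZ_{G,\Lambda}\iso\Rep(\check G_\zeta)^\epsilon$. It is the identity on graded vector spaces, and its tensor structure is multiplication by $s(\nu,\mu)$ on $V_\nu\otimes V'_\mu$. On each weight space, $e_i^n/n!=\pm E_i^{(n\delta_i)}$ and $f_i^n/n!=\pm F_i^{(n\delta_i)}$.
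\end{lem}

\begin{proof}
Let $V\in\cZ_{G,\Lambda}$. Its weights lie in $X^\sharp$. By \eqref{eq_divided}, $E_i^{(n)}$ and $F_i^{(n)}$ vanish on $V$ unless $\delta_i\mid n$. For $\delta_i<\infty$ put $a_i=\delta_i\alpha_i$ and $\tau_i=v_i^{\delta_i^2}=\pm1$. Define operators on $V_\nu$ by
$$
e_i=s(a_i,\nu)E_i^{(\delta_i)},\qquad f_i=\tau_i\,s(a_i,a_i)\,s(\nu,a_i)F_i^{(\delta_i)} .
$$
Let $h=\langle\nu,\check\alpha_i\rangle/\delta_i$. Then $s(a_i,\nu)s(\nu,a_i)=\beta(a_i,\nu)=\tau_i^h$. By \cite[23.1.3, 34.1.2]{Lu}, we have $[E_i^{(\delta_i)},F_i^{(\delta_i)}]=\tau_i^{h+1}h$ on $V_\nu$, and $E_i^{(n\delta_i)}=\pm(E_i^{(\delta_i)})^n/n!$. The same formula holds for $F_i$.

It follows that $[e_i,f_i]=h$ on $V_\nu$, and that $[e_i,f_j]=0$ for $i\ne j$. Since $V$ is finite-dimensional, the Serre relations follow, and $V$ is a $\check G_\zeta$-module. By \eqref{eq_coproduct}, conjugation by $s$ makes $e_i$ and $f_i$ primitive. It also turns the braiding into the sign rule. We have obtained a fully faithful symmetric monoidal functor which preserves simple objects.

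It remains to show that the simple $\dU_\Lambda$-module $L$ of highest weight $\lambda\in X^+\cap X^\sharp$ is central. Let $w$ be its highest weight vector and $p:L\to\Lambda$ the coefficient of $w$. Let $\varphi$ be the double braiding on $L\otimes V'$ minus the identity. By \eqref{eq_double}, $(p\otimes1)\varphi$ vanishes on $w\otimes V'$. This subspace generates $L\otimes V'$ under the $F_i^{(n)}$, and $p\otimes1$ commutes with these operators. Hence $(p\otimes1)\varphi=0$. The image of the evaluation map $\on{Im}(\varphi)\otimes V'^*\to L$ is then a submodule killed by $p$. It is zero, so $\varphi=0$.
\end{proof}

\subsection{Schur algebras}\label{sect_schur}
The universal coefficient ring is $R=\OO[\Gamma]$, with the tautological $\zeta$. By a \emph{character} we mean a homomorphism $\chi:\Gamma\to\KK^*$ of finite order. For an $R$-module $Q$ put $Q_\chi=Q\otimes_{R,\chi}\KK$. We call $Q$ \emph{separated} if $Q\to\prod_\chi Q_\chi$ is injective.

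A \emph{permutation module} is a module $\OO[\Sigma]$, where $\Sigma$ is a $\Gamma$-set with finitely many orbits. Permutation modules are separated, because finitely generated abelian groups are residually finite. They are stable under $\otimes_R$, since $\OO[\Sigma]\otimes_R\OO[\Sigma']=\OO[\Sigma\times^\Gamma\Sigma']$.

From now on $\pi$ denotes a finite subset of $X^+$ which is closed under going down in the dominance order. Let $S^\pi_\Lambda$ be the quotient of $\dU_\Lambda$ by the relations \eqref{eq_center} and by the idempotents $1_\nu$ with $\nu\notin W\pi$. It is a quotient of a generalized $q$-Schur algebra \cite{Doty}. Its finitely generated modules are the objects of $\cZ_{G,\Lambda}$ with weights in $W\pi$, and $S^\pi_\Lambda=S^\pi_R\otimes_R\Lambda$.

Fix a reduced word $(i_1,\dots,i_n)$ for $w_0$. Each element of the crystal $B(\lambda)$ has a string $\ba=(a_1,\dots,a_n)$, and is equal to $\tilde f_{i_1}^{a_1}\cdots\tilde f_{i_n}^{a_n}b_\lambda$. Put $F_\ba=F_{i_1}^{(a_1)}\cdots F_{i_n}^{(a_n)}$ and $E_\ba=E_{i_n}^{(a_n)}\cdots E_{i_1}^{(a_1)}$. We use two known facts.
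\begin{itemize}
\item The $F_\ba$, applied to the highest weight vector, form a basis of the Weyl module over $\ZZ[v^{\pm1}]$. Indeed, they are unitriangular to the canonical basis in the lexicographic order (\cite[\S10]{Li}, \cite[14.3.2]{Lu}).
\item Let $\Lambda$ be a domain and $\lambda\in X^+\cap X^\sharp$. The operators $\tilde f_i^{\delta_i}$ generate from $b_\lambda$ a copy of the crystal of highest weight $\lambda$ for $\check G_\zeta$ \cite[Theorem 5.1]{Ka}.
\end{itemize}
Let $\lambda\in\pi$ and let $\ba,\bb$ be strings of $B(\lambda)$. Write $\Gamma_{\lambda,\ba,\bb}$ for the subgroup generated by $\Gamma_\lambda$ and all the $q_{i_k}^{a_k}$, $q_{i_k}^{b_k}$. By \eqref{eq_divided} it fixes the monomial $F_\ba1_\lambda E_\bb\in S^\pi_\Lambda$.

\begin{lem}\label{lem_schur}
The monomials $F_\ba1_\lambda E_\bb$ span $S^\pi_\Lambda$. Over a field of characteristic zero, those with $\zeta(\Gamma_{\lambda,\ba,\bb})=1$ form a basis. Over $R$, the monomials give an isomorphism $\bigoplus\OO[\Gamma/\Gamma_{\lambda,\ba,\bb}]\iso S^\pi_R$.
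\end{lem}

\begin{proof}
Let $\lambda$ be maximal in $\pi$, and write $S=S^\pi_\Lambda$. For weight reasons, $E_i^{(n)}1_\lambda=0$ for $n>0$, and $F_i^{(n)}1_\lambda=0$ for $n>\langle\lambda,\check\alpha_i\rangle$. So $S1_\lambda$ is a quotient of the Weyl module \cite[23.3]{Lu}, and is spanned by the $F_\ba1_\lambda$. The anti-involution exchanging $E_i$ and $F_i$ shows that the $1_\lambda E_\bb$ span $1_\lambda S$. The braid group action gives $S/S1_\lambda S=S_\Lambda^{\pi-\{\lambda\}}$. The first claim follows by induction.

Over a field of characteristic zero, the monomials with $\zeta(\Gamma_{\lambda,\ba,\bb})\ne1$ vanish. By the second fact above, the number of the others is at most the sum of the squares of the dimensions of the irreducible $\check G_\zeta$-modules with highest weights in $\pi$. This sum is $\dim S$ by Lemma~\ref{lem_char0}, which proves the second claim.

The map in the third claim is surjective, and is bijective at every character. Its source is separated, so it is injective.
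\end{proof}

\subsection{Theorem~\ref{thm_main} implies Theorem~\ref{thm_domain}}
Let $\cZ^\sharp\subset\cZ_{G,\Lambda}$ consist of the modules with weights in $X^\sharp$ on which $E_i^{(n)}=F_i^{(n)}=0$ unless $\delta_i\mid n$. It is closed under subquotients and tensor products. It contains the torsion-free objects by \eqref{eq_center} and \eqref{eq_divided}. Let $S^{\pi,\sharp}_\Lambda$ be the corresponding quotient of $S^\pi_\Lambda$.

The torsion subgroup of $\zeta(\Gamma)$ is cyclic. So $\zeta$ factors through a domain $\Lambda_0=\ZZ[\mu_n][u_1^{\pm1},\dots,u_k^{\pm1}]$, with the same kernel in $\Gamma$, and $S^{\pi,\sharp}_\Lambda=S^{\pi,\sharp}_{\Lambda_0}\otimes\Lambda$. By Lemma~\ref{lem_schur}, $S^{\pi,\sharp}_{\Lambda_0}$ is spanned by a basis of its generic fibre. Hence it is free. By Lemma~\ref{lem_char0}, it is the subalgebra of the generic fibre generated by the $1_\nu$, $e_i^n/n!$ and $f_i^n/n!$.

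This subalgebra is the generalized Schur algebra of $\check G_\zeta$ for $\pi\cap X^\sharp$. After any base change, its modules are the representations of $\check G_\zeta$ with weights in $W\pi$ \cite{Don,Doty}. The coproducts agree, since they agree on the generic fibre. Therefore $\cZ^\sharp\iso\Rep(\check G_\zeta)^\epsilon$.

If the ideals in the theorem are all zero or $\Lambda$, then $\cZ^\sharp=\cZ_{G,\Lambda}$ by \eqref{eq_center} and \eqref{eq_divided}. Otherwise one of them is nonzero and lies in a maximal ideal $\fm$. Over $\Lambda/\fm$, either the lattice $X^\sharp$ grows or some $\delta_i$ drops. The dual group over $\Lambda/\fm$ then has a representation with a weight outside $X^\sharp$, or one with $E_i^{(n)}\neq0$ for some $n$ not divisible by $\delta_i$. This is an object of $\cZ_{G,\Lambda}$ outside $\cZ^\sharp$. \qed

\section{Proof of Theorem~\ref{thm_main}}

\subsection{Functors $r_M$}
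Let $P\supset B$ be a parabolic subgroup with Levi factor $M\supset T$. Consider the diagram $\Gr_M\xleftarrow{\ft}\Gr_P\xrightarrow{\fs}\Gr_G$. The two pull-backs of $\fL_j$ to $\Gr_P$ are canonically isomorphic, so the diagram lifts to the $\TT$-torsors. Let $r_M$ be the functor $\ft_!\fs^*$, shifted by $[\langle\nu,2\check\rho-2\check\rho_M\rangle]$ on the component of $t^\nu$. These functors are transitive in $M$ by base change.

\begin{lem}\label{lem_CT}
The functor $r_M:\cP_{G,\Lambda}\to\cP_{M,\Lambda}$ is exact, faithful and symmetric monoidal. It commutes with the extension of scalars $\pH(-\otimes^L_\Lambda\Lambda')$.
\end{lem}

\begin{proof}
Let $\Gm$ act through a central cocharacter of $M$ that defines $P$. Near a fixed point, trivialize the $\fL_j$ by eigensections. A twisted equivariant sheaf then becomes weakly equivariant in the sense of \cite{Br}. Braden's theorem gives $\ft_!\fs^*\iso\ft^-_*(\fs^-)^!$, where the minus signs refer to the opposite parabolic.

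By \cite[Theorem 3.2]{MV}, the intersections $S_\nu\cap\Gr^\lambda$ and $S_\nu^-\cap\Gr^\lambda$ have pure dimensions $\langle\lambda+\nu,\check\rho\rangle$ and $\langle\lambda-\nu,\check\rho\rangle$, if nonempty. As in \cite[Theorem 3.5]{MV}, the two expressions for $r_T$ then show that it is right and left $t$-exact. If $\Gr^\lambda$ is open in the support of $K$, the stalk of $r_TK$ at $t^\lambda$ is the fibre of the local system $K|_{\Gr^\lambda}$. So $r_T$ is faithful. Transitivity now implies that $r_M$ is $t$-exact and faithful. Compatibility with scalars follows from $t$-exactness and the projection formula.

Apply the same construction over $\BA^2$. The functor $\ft_!\fs^*$ commutes with $*$-restriction to the diagonal, and $\ft^-_*(\fs^-)^!$ commutes with $!$-restriction. So the constant term of $K_1*_{\BA^2}K_2$ is the intermediate extension from $x\neq y$. On that locus the K\"unneth formula identifies it with $r_MK_1*_{\BA^2}r_MK_2$. Restriction to the diagonal gives the tensor structure. The constraints can be checked off the diagonals, where the signs coming from the shift are absorbed by the modification of Section~\ref{sect_fusion}.
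\end{proof}

\subsection{Fibre functor}

\begin{lem}\label{lem_torus}
There is a symmetric monoidal equivalence $\cP_{T,\Lambda}\iso\cZ_{T,\Lambda}$.
\end{lem}

\begin{proof}
Choose points $\sigma_\nu\in\Gra_T$ over the $t^\nu$. Taking stalks at these points gives an equivalence of abelian categories. The section $(z-x)^\nu(z-y)^\mu$ of the Grassmannian over $\BA^2$ has a unique lift $\sigma_{\nu,\mu}$ which equals $\sigma_{\nu+\mu}$ on the diagonal. The Vandermonde determinant shows that, for $x\ne y$,
$$
\sigma_{\nu,\mu}=c(\nu,\mu)\cdot\bigl((x-y)^{\pm2\kappa_j(\nu,\mu)}\bigr)_j\cdot(\sigma_\nu\otimes\sigma_\mu),
$$
with $c(\nu,\mu)\in\TT(\sk)$ and a fixed sign in the exponent. Here $c$ is a $2$-cocycle. It is symmetric, because the lines and the exponents are even. So it is a coboundary, and we rescale the $\sigma_\nu$ to get $c=1$.

The pull-back of $\cL^\zeta$ under the middle factor is the local system in the variable $x-y\in\Gm$ with monodromy $\beta(\nu,\mu)^{\pm2}$. This monodromy is trivial on $V_\nu\otimes V'_\mu$. Trivialize the local system there by its fibre at $x-y=1$. These trivializations are multiplicative in $\nu$ and $\mu$, so they define a monoidal structure. Exchanging $x$ and $y$ is a half-turn in $x-y$, and it multiplies the trivialization by $\beta(\nu,\mu)$.
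\end{proof}

Let $\omega=\bigoplus\omega_\nu:\cP_{G,\Lambda}\to\cZ_{T,\Lambda}$ be the composite of $r_T$ with this equivalence. The point $\sigma_\nu$ gives equivariant sections of $\Gra_G$ over $S_\nu$ and $S_\nu^-$. Using them to untwist $K$, we have
\begin{equation}\label{eq_weights}
\omega_\nu(K)=H^{d_\nu}_c(S_\nu,K)=H^{d_\nu}_{S^-_\nu}(K).
\end{equation}

Now take $\Lambda=R$. The torsor $\cT_\lambda$ defines a covering of the smooth locus of $S_\nu\cap\Gr^\lambda$. Let $\Sigma_{\lambda,\nu}$ be its set of connected components. The $\Gamma$-orbits on this set correspond to the irreducible components of $S_\nu\cap\Gr^\lambda$. Define $\Sigma^-_{\lambda,\nu}$ in the same way from $S^-_\nu$. By $t$-exactness we may compute \eqref{eq_weights} on $j_!$ and $j_*$ before truncation, as in \cite[Proposition 3.10]{MV}. We get a top degree cohomology group with compact supports, and a lowest degree local cohomology group:
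\begin{equation}\label{eq_standard}
\omega_\nu(\Delta_\lambda)=\OO[\Sigma_{\lambda,\nu}],\qquad \omega_\nu(\nabla_\lambda(Q))=\Hom_R(\OO[\Sigma^-_{\lambda,\nu}],Q).
\end{equation}

The characteristic zero theorem enters in the following form. We write $\cP_{G,\chi}$ and $\cZ_{G,\chi}$ for the categories over $\KK$ attached to a character $\chi$.

\begin{prop}[{\cite{FL}, \cite{Ly}, \cite[Theorem B]{Zh}}]\label{prop_known}
The category $\cP_{G,\chi}$ is rigid and semisimple. Its simple objects are the $\Delta_\lambda$ with $\lambda\in X^+\cap X^\sharp$. The weight multiplicities of $\omega(\Delta_\lambda)$ are those of the irreducible $\check G_\chi$-module of highest weight $\lambda$.
\end{prop}

Twist the tensor structure of $\omega$ by $s$, and the commutativity constraint by $\epsilon$. Then $\omega$ is a fibre functor on $\cP_{G,\chi}$. Its Tannaka group is connected reductive, with weight lattice $X^\sharp$; see \cite[4.3]{FL} and \cite[\S9]{BR}. Its root datum is determined by the irreducible characters, so it is that of $\check G_\chi$. Let $M_i$ be the Levi subgroup of $G$ with simple root $\check\alpha_i$. The functor $r_{M_i}$ identifies the Tannaka group for $M_i$ with the corresponding Levi subgroup.

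By Lemma~\ref{lem_char0}, a choice of simple root vectors $e_i$ now gives a tensor equivalence $\cP_{G,\chi}\iso\cZ_{G,\chi}$ compatible with $\omega$. The resulting operators $E_i^{(n)},F_i^{(n)}$ come from $M_i$ and depend only on $e_i$. Replacing $e_i$ by $ce_i$ multiplies $E_i^{(n\delta_i)}$ by $c^n$.

We call a choice of the $e_i$ for all characters $\chi$ a \emph{pinning}. For $K\in\cP_{G,R}$, a pinning makes $\dU_R$ act on each $\omega(K)_\chi$. This action is functorial in $K$ and compatible with tensor products.

\subsection{Structure of the algebra $A^\pi$}
Let $\cP^\pi_\Lambda$ be the subcategory of sheaves supported on $Y_\pi=\bigcup_{\lambda\in\pi}\Gr^\lambda$. The functor $\omega_\nu$ on $\cP^\pi_\Lambda$ is represented by a projective object $P_\nu$, constructed as in \cite[Proposition 9.1]{MV}. Namely, take the twisted sheaf on $S_\nu^-\cap Y_\pi$ that becomes $\Lambda[-d_\nu]$ after untwisting. Extend it by zero, and average it with compact supports over a finite-dimensional quotient of $G(\bO)$. By \eqref{eq_weights}, the result lies in perverse degrees $\le0$, and its $\pH$ represents $\omega_\nu$. This construction commutes with extension of scalars.

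The sum of the $P_\nu$ is a projective generator. So $\omega$ identifies $\cP_\Lambda^\pi$ with the category of finitely generated modules over the finite $\Lambda$-algebra $A^\pi_\Lambda=\on{End}(\omega|_{\cP^\pi_\Lambda})$. Writing $1_\nu$ for the projection onto $\omega_\nu$, we have
$$
A_\Lambda^\pi1_\nu=\omega(P_\nu),\qquad A^\pi_\Lambda=A^\pi_R\otimes_R\Lambda .
$$
Until the last step of the proof we take $\Lambda=R$ and omit it from the notation.

\begin{lem}\label{lem_separated}
The $R$-module $A^\pi$ is separated.
\end{lem}

\begin{proof}
Write $A=A^\pi$ and let $\lambda$ be maximal in $\pi$. On $\cP^\pi$, the functor $\omega_\lambda$ is the restriction to the open orbit $\Gr^\lambda$. Hence $P_\lambda=\Delta_\lambda$, $1_\lambda A1_\lambda=R/I_\lambda$, and $A/A1_\lambda A=A^{\pi-\{\lambda\}}$.

The right adjoint of $\omega_\lambda$ is $\nabla_\lambda$, so $\omega_\nu(\nabla_\lambda(Q))=\Hom_R(1_\lambda A1_\nu,Q)$. By \eqref{eq_standard}, both $A1_\lambda$ and $1_\lambda A$ are permutation modules. In the exact sequence
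$$
A1_\lambda\otimes_R1_\lambda A\to A\to A^{\pi-\{\lambda\}}\to0
$$
the first term is therefore separated. The third term is separated by induction. The first map is injective at every $\chi$, because $A_\chi$ is a product of matrix algebras in which $1_\lambda$ is zero or a primitive idempotent. It follows that $A$ is separated.
\end{proof}

The next lemma is a geometric analogue of Lusztig's presentation of the tensor product of a highest and a lowest weight module \cite[23.3]{Lu}.

\begin{lem}\label{lem_projective}
Fix $\pi$ and $\nu\in W\pi$. Let $\mu\in X^+$ have all $\langle\mu,\check\alpha_i\rangle$ sufficiently large, and put $\lambda=\nu-w_0\mu$. Then $P_\nu/I_\mu P_\nu$ is a quotient of $\Delta_\lambda*\Delta_\mu$.
\end{lem}

\begin{proof}
The objects $K\in\cP^\pi$ killed by $I_\mu$ form a subcategory closed under subquotients. So it suffices to identify $\Hom(\Delta_\lambda*\Delta_\mu,K)$ with $\omega_\nu(K)$ for such $K$, functorially in $K$.

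Put $d=d_\lambda+d_\mu$, and restrict $m$ to $\Gr^\lambda\tilde\times\Gr^\mu$. By right exactness, $\Delta_\lambda*\Delta_\mu=\pH(m_!\cL[d])$, where $\cL$ is an equivariant twisted local system of rank one over $R/(I_\lambda+I_\mu)$. By semismallness, $m^!K$ lies in ordinary degrees $\ge-d$. Thus $\Hom(\Delta_\lambda*\Delta_\mu,K)$ is the module of sections of the untwisted $G(\bO)$-equivariant sheaf $\mathcal Hom(\cL,\cH^{-d}m^!K)$.

The space $\Gr^\lambda\tilde\times\Gr^\mu$ is a homogeneous fibration over $\Gr^\lambda$ with fibre $\Phi=t^\lambda\Gr^\mu$. Both $G(\bO)$ and the stabilizer of $t^\lambda$ are connected. So the global sections are the same as the sections over $\Phi$. If $i$ is the inclusion of $\Phi$ in $\Gr_G$, then $m^!K|_\Phi=i^!K[2d_\lambda]$. The relevant sheaf on $\Phi$ is therefore $\cH^{d_\nu}(i^!K)$, and the lower cohomology sheaves vanish.

We claim that $\Phi\cap Y_\pi=S_\nu^-\cap Y_\pi$. For $\eta\in W\pi$, the points of $S_\eta^-\cap Y_\pi$ have the form $ut^\eta$ with $u$ in a bounded subgroup of $U^-(\bF)$. For large $\lambda$, conjugation by $t^{-\lambda}$ moves this subgroup into $U^-(\bO)$. Hence
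$$
t^{-\lambda}(S^-_\eta\cap Y_\pi)\subset U^-(\bO)\,t^{\eta-\lambda}\subset\Gr^{w_0(\eta-\lambda)} .
$$
The last orbit is $\Gr^\mu$ exactly when $\eta=\nu$. This proves the claim.

It also shows that $S_\nu^-\cap Y_\pi$ lies in one orbit of $t^\lambda U^-(\bO)t^{-\lambda}$. On this orbit $\cL$ becomes constant after untwisting, by equivariance. So $\Hom(\Delta_\lambda*\Delta_\mu,K)$ is the part of $H^{d_\nu}_{S_\nu^-}(K)=\omega_\nu(K)$ killed by $I_\lambda+I_\mu$. This is all of $\omega_\nu(K)$, since $I_\lambda\subset I_\nu+I_\mu$.
\end{proof}

A pinning gives isomorphisms $S^\pi_\chi\iso A^\pi_\chi$. We call it \emph{integral} if, for all $\pi$, the resulting elements $E_i^{(n)}1_\nu$ and $F_i^{(n)}1_\nu$ of $\prod_\chi A^\pi_\chi$ lie in $A^\pi$. By Lemma~\ref{lem_separated}, an integral pinning defines homomorphisms $\phi^\pi:S^\pi\to A^\pi$, compatible as $\pi$ varies. They are injective, because $S^\pi$ is separated by Lemma~\ref{lem_schur}.

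\begin{lem}\label{lem_criterion}
Suppose that the pinning is integral, and that every $\omega(\Delta_\lambda)$ is generated over $\dU$ by its $\lambda$-weight space. Then every $\phi^\pi$ is an isomorphism.
\end{lem}

\begin{proof}
The module $\omega(\Delta_\lambda*\Delta_\mu)=\omega(\Delta_\lambda)\otimes_R\omega(\Delta_\mu)$ is a permutation module. So $\dU$ acts on it through \eqref{eq_coproduct}, as it does at each $\chi$. Both factors are quotients of Weyl modules. Hence the tensor product is generated by one vector of weight $\lambda+w_0\mu$, the product of a highest and a lowest weight vector \cite[23.3.6]{Lu}.

Let $\fm\subset R$ be a maximal ideal. Put $C=A^\pi/\fm A^\pi$, and let $C'\subset C$ be the image of $S^\pi$. The field $R/\fm$ is finite, so $I_\mu\subset\fm$ when $\mu$ is a sufficiently divisible multiple of a regular dominant coweight. By Lemma~\ref{lem_projective}, $C1_\nu=C'x$ for some $x\in1_\nu C1_\nu$.

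Write $1_\nu=yx$ with $y\in1_\nu C'1_\nu$. In the finite-dimensional algebra $1_\nu C1_\nu$, the element $x$ is the inverse of $y$, hence a polynomial in $y$. So $x\in C'$, and $C=C'$. By Nakayama's lemma $\phi^\pi$ is surjective.
\end{proof}

\subsection{Rank one}
Let $G$ have semisimple rank one, and omit the index $i$. For $\lambda\in X^+$ and $0\le k\le\langle\lambda,\check\alpha\rangle$, put $\lambda[k]=w_0\lambda+k\alpha$. Let $u$ be a parametrization of $U$. A matrix computation for $\on{PGL}_2$ gives
\begin{equation}\label{eq_cell}
S_{\lambda[k]}\cap\overline{\Gr^\lambda}=\{\,t^{\lambda[k]}u(f/t^k)\mid f\in\sk[t],\ \deg f<k\,\}\cong\BA^k .
\end{equation}
The intersection $Z_{\lambda,k}$ of this set with $\Gr^\lambda$ is open and nonempty. So $\Gamma$ acts transitively on $\Sigma_{\lambda,k}:=\Sigma_{\lambda,\lambda[k]}$.

The following lemma is proved by degenerating cycles, a method used in the untwisted case in \cite{BGL}.

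\begin{lem}\label{lem_fusion}
There is a morphism $\theta:\Delta_{\lambda+\mu}\to\Delta_\lambda*\Delta_\mu$ with the following property. For $0\le a\le\langle\lambda,\check\alpha\rangle$ and $0\le b\le\langle\mu,\check\alpha\rangle$, the component
$$
\OO[\Sigma_{\lambda+\mu,a+b}]\to\OO[\Sigma_{\lambda,a}\times^\Gamma\Sigma_{\mu,b}]
$$
of $\omega(\theta)$ sends basis elements to basis elements, up to sign.
\end{lem}

\begin{proof}
Put $K=\Delta_\lambda*_{\BA^2}\Delta_\mu$. Its support contains an open subset $\cU$ with fibres $\Gr^\lambda\times\Gr^\mu$ for $x\ne y$ and $\Gr^{\lambda+\mu}$ for $x=y$. Over $\cU$ the convolution map is proper and bijective. So $K|_\cU$ is the shifted local system associated with a $\Gamma/\Gamma_\lambda\Gamma_\mu$-torsor $\cT$, the twisted product of $\cT_\lambda$ and $\cT_\mu$. On the fibre over $(0,0)$ choose an equivariant map $\cT_{\lambda+\mu}\to\cT$. It defines $\theta$ by adjunction.

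Put $\nu=\lambda[a]$ and $\nu'=\mu[b]$. Let $\cH$ be the pull-back along $\sigma_{\nu,\nu'}$ of the constant term of $K$. This is a sheaf on $\BA^2$, with stalk $\omega_{\nu+\nu'}(\Delta_\lambda*\Delta_\mu)$ at the origin. By the proofs of Lemmas~\ref{lem_CT} and \ref{lem_torus}, it is the sum of the constant sheaf $\omega_\nu(\Delta_\lambda)\otimes\omega_{\nu'}(\Delta_\mu)$ and a sheaf supported on the diagonal. So the $(\nu,\nu')$-component of the tensor structure is the cospecialization map of $\cH$ from the origin to a nearby point with $x\ne y$.

By base change, $\cH$ is a direct image with compact supports of $K$, taken along the family with fibres $S_\nu\times S_{\nu'}$ and $S_{\nu+\nu'}$. By \eqref{eq_cell} and partial fractions, this family meets the support of $K$ inside the closed subscheme $\BA^{a+b}\times\BA^2$ of points
$$
(z-x)^\nu(z-y)^{\nu'}\,u\!\left(\frac{f(z)}{(z-x)^a(z-y)^b}\right),\qquad\deg f<a+b .
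$$
Its intersection $\cW$ with $\cU$ is open in $\BA^{a+b}\times\BA^2$. Hence $\cW$ is smooth over $\BA^2$, with fibres $Z_{\lambda,a}\times Z_{\mu,b}$ and $Z_{\lambda+\mu,a+b}$. The torsor $\cT$ defines a covering of $\cW$. Let $p$ be the smooth map from this covering to $\BA^2$. Extension by zero gives a morphism $R^{2(a+b)}p_!\OO\to\cH$.

For $w\in\Sigma_{\lambda+\mu,a+b}$, the element $\theta(w)$ is the image of the class of a connected component of $p^{-1}(0,0)$. Choose a local section of $p$ through this component. Its Gysin class is a local section of $R^{2(a+b)}p_!\OO$, whose value at each point is the class of the component of the fibre that the section meets. So $\theta(w)$ cospecializes to the class of a single component of a nearby fibre.

The trivialization of Lemma~\ref{lem_torus} amounts to a choice of a point in a $\Gamma$-torsor. It therefore takes this class to an element of $\Sigma_{\lambda,a}\times^\Gamma\Sigma_{\mu,b}$, up to the K\"unneth sign.
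\end{proof}

\begin{lem}\label{lem_pinning}
There is a pinning such that each $\omega(\Delta_\lambda)$ is stable under $\dU$ inside $\prod_\chi\omega(\Delta_\lambda)_\chi$, and is generated over $\dU$ by its $\lambda$-weight space.
\end{lem}

\begin{proof}
Start with any pinning and choose elements $w_{\lambda,k}\in\Sigma_{\lambda,k}$. Let $\cX_{\lambda,k}$ be the set of characters that are trivial on $\Gamma_\lambda$ and on $q^k$. By Proposition~\ref{prop_known}, the $\lambda[k]$-weight space of $\omega(\Delta_\lambda)_\chi$ is zero for $\chi\notin\cX_{\lambda,k}$. For $\chi\in\cX_{\lambda,k}$ it is a line, and in this line
$$
w_{\lambda,k}=c_{\lambda,k}(\chi)\,E^{(k)}w_{\lambda,0},\qquad c_{\lambda,k}(\chi)\in\KK^* .
$$
Call a function on a set of characters \emph{monomial} if it has the form $\chi\mapsto\pm\chi(g)$, with a fixed sign and a fixed $g\in\Gamma$. At each $\chi$ the map $\theta$ commutes with $E^{(a+b)}$. The coefficients in \eqref{eq_coproduct} lie in $\Gamma$. So Lemma~\ref{lem_fusion} shows that, for any pinning,
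\begin{equation}\label{eq_cocycle}
\frac{c_{\lambda+\mu,a+b}}{c_{\lambda,a}\,c_{\mu,b}}\quad\text{is monomial on }\ \cX_{\lambda,a}\cap\cX_{\mu,b}.
\end{equation}

Put $c_n=c_{n\alpha,n}$. It is defined on $\cX_n=\{\chi\mid\chi(q)^n=1\}$, since $\Gamma_{n\alpha}\subset\langle q^n\rangle$. We make $c_n$ monomial by induction on $n\geq1$. At step $n$ we change the pinning only at those $\chi$ for which $\chi(q)$ has order exactly $n$. This does not affect the earlier steps.

Let $d$ be a proper divisor of $n$. Apply \eqref{eq_cocycle} to $n=d+(n-d)$. By induction, $c_n$ is given on $\cX_d$ by an element $h_d\in\pm\Gamma$. For two proper divisors $d$ and $d'$, the elements $h_d$ and $h_{d'}$ agree on $\cX_{\gcd(d,d')}$. Permutation modules are separated, so $h_d/h_{d'}\in\langle q^{\gcd(d,d')}\rangle$.

In particular $h_d=h_1q^{k_d}$ for some integers $k_d$. Let $L$ be the order of $q$ in $\Gamma$, with $L=0$ if this order is infinite. Then $k_d\equiv k_{d'}$ modulo $\gcd(d,d',L)$. By the Chinese remainder theorem there is an integer $k$ with $k\equiv k_d$ modulo $\gcd(d,L)$ for all $d$. The element $h=h_1q^k$ then gives $c_n$ on every $\cX_d$. For $n=1$ we take $h=1$. At the remaining characters of $\cX_n$ we have $\delta=n$, and we rescale $e$ so that $c_n(\chi)=\chi(h)$. This completes the induction.

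Now let $\lambda$ and $k>0$ be arbitrary. Apply \eqref{eq_cocycle} with $\mu=k\alpha$, first for $(a,b)=(k,0)$ and then for $(a,b)=(0,k)$. Both relations hold on $\cX_{\lambda,k}$, and $c_{\lambda,0}=c_{\mu,0}=1$. So $c_{\lambda,k}/c_k$ is monomial, and hence so is $c_{\lambda,k}$.

Therefore $E^{(k)}w_{\lambda,0}\in\pm\Gamma\cdot w_{\lambda,k}$ in the product over all $\chi$. Thus $\omega(\Delta_\lambda)$ is the $R$-span of the $E^{(k)}w_{\lambda,0}$. The vector $w_{\lambda,0}$ is killed by the $F^{(n)}$ with $n>0$, so this span is the $\dU$-module generated by $w_{\lambda,0}$. It is also generated by the opposite extremal vector.
\end{proof}

\begin{lem}\label{lem_rank_one}
The pinning of Lemma~\ref{lem_pinning} is integral, and the $\phi^\pi$ are isomorphisms.
\end{lem}

\begin{proof}
Fix $\pi$, $\nu\in W\pi$ and $n>0$. Let $\mu$ be a large multiple of $n\alpha$ and put $\lambda=\nu+\mu$. By Lemma~\ref{lem_projective} there is a surjection
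$$
\omega(\Delta_\lambda*\Delta_\mu)\to A^\pi1_\nu/I_\mu A^\pi1_\nu .
$$
We have $I_\mu\subset I_{n\alpha}\subset I_\nu+I_{\nu+n\alpha}$. So $I_\mu$ kills $1_{\nu+n\alpha}A^\pi1_\nu$, and this module is the $(\nu+n\alpha)$-weight space of the target.

Let $x$ be a vector of weight $\nu$ that maps to $1_\nu$. By Lemma~\ref{lem_pinning} and \eqref{eq_coproduct}, the source is stable under $\dU$, so it contains $E^{(n)}x$. The image of $E^{(n)}x$ is an element of $1_{\nu+n\alpha}A^\pi1_\nu$. It equals $E^{(n)}1_\nu$ at every $\chi$ that kills $I_\mu$, by functoriality. At the other characters both are zero. Thus $E^{(n)}1_\nu\in A^\pi$. The same argument applies to $F^{(n)}1_\nu$. The second claim follows from Lemma~\ref{lem_criterion}.
\end{proof}

\subsection{Arbitrary rank}
Return to a general $G$. For each $M_i$ choose a pinning as in Lemma~\ref{lem_pinning}. Together these form a pinning for $G$. It is integral, because endomorphisms of the fibre functor of $M_i$ give endomorphisms of $\omega$ through $r_{M_i}$. We verify the other hypothesis of Lemma~\ref{lem_criterion}, using the geometry behind the crystal of Braverman and Gaitsgory \cite{BG}.

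\begin{lem}\label{lem_generation}
The module $\omega(\Delta_\lambda)$ is generated over $\dU$ by its $\lambda$-weight space.
\end{lem}

\begin{proof}
Let $V$ be the submodule generated by $\omega_\lambda(\Delta_\lambda)$. Let $\nu<\lambda$, and assume by induction that $V$ contains all weight spaces of weight $>\nu$. Let $Z$ be an irreducible component of $S_\nu\cap\Gr^\lambda$. We must show that $V$ contains the summand of $\omega_\nu(\Delta_\lambda)$ attached to $Z$ by \eqref{eq_standard}.

Let $\ft_i$ be the map $\ft$ for $M_i$, restricted to the connected component through $t^\nu$. Then $S_\nu=\ft_i^{-1}(S_\nu^{M_i})$. Let $Y_i\subset\Gr_{M_i}$ be the union of the orbits $\Gr_{M_i}^\eta$ with $\eta\in\nu-\ZZ_{\ge0}\alpha_i$ dominant for $M_i$. It is closed. The intersection $S_\nu^{M_i}\cap Y_i$ is empty if $\nu$ is not dominant for $M_i$, and is open in $Y_i$ if it is.

Suppose that $\ft_i(Z)\subset Y_i$. Then $Z$ is dense in an irreducible component of $\Gr^\lambda\cap\ft_i^{-1}(Y_i)$. The connected group $M_i(\bO)$ preserves this set, so it preserves $\overline Z$. If this happened for all $i$, then $\overline Z$ would be stable under $G(\bO)$. This is impossible, since $\dim Z<d_\lambda$. So we may choose $i$ with $\ft_i(Z)\not\subset Y_i$.

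Let $K$ be the part of $r_{M_i}(\Delta_\lambda)$ on the component of $t^\nu$. By Lemma~\ref{lem_rank_one}, there is a subobject $K'\subset K$ with $\omega(K')=V\cap\omega(K)$. The quotient $K/K'$ has no weights $\nu+n\alpha_i$ with $n>0$, so it is supported on $Y_i$.

The summand attached to $Z$ is the image of the top cohomology with compact supports of any sufficiently small dense open subset of $Z$. Choose this subset disjoint from $\ft_i^{-1}(Y_i)$. Then the summand lies in the image of
$$
H_c^\bullet(S^{M_i}_\nu-Y_i,K)\to H^\bullet_c(S_\nu^{M_i},K).
$$
So it maps to zero in $\omega_\nu(K/K')$, and it lies in $V$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm_main}]
By Lemmas~\ref{lem_criterion} and \ref{lem_generation}, every $\phi^\pi:S^\pi\to A^\pi$ is an isomorphism. Tensor these isomorphisms with $\Lambda$ and let $\pi$ grow. We see that $\omega$ lifts to an equivalence $\cP_{G,\Lambda}\iso\cZ_{G,\Lambda}$ which commutes with extension of scalars. For $\lambda$ maximal in $\pi$, it takes $\Delta_\lambda=P_\lambda$ to $S^\pi_\Lambda1_\lambda$. This is the largest quotient of the Weyl module satisfying \eqref{eq_center}.

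It remains to check that the isomorphism $\omega(K_1)\otimes\omega(K_2)\iso\omega(K_1*K_2)$ is $\dU_\Lambda$-linear. Both sides are right exact in each variable and commute with extension of scalars. So we may assume that $\Lambda=R$, and that the $K_i$ are the projective generators with $\omega(K_i)=A^{\pi_i}$. By Lemma~\ref{lem_schur}, $A^{\pi_1}\otimes_RA^{\pi_2}$ is a permutation module, hence separated. So it suffices to check linearity at each character, where it holds by construction.

The equivalence respects the unit, associativity and commutativity constraints, because the faithful functors from both categories to $\cZ_{T,\Lambda}$ do.
\end{proof}

\end{document}
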